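\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}\newcommand{\cV}{\mathcal V}\newcommand{\cX}{\mathcal X}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}\newcommand{\fF}{\mathfrak F}
\newcommand{\sG}{\mathsf G}\newcommand{\se}{\mathsf e}\newcommand{\sL}{\mathsf L}
\newcommand{\bn}{\mathbf n}\newcommand{\e}{\varepsilon}\newcommand{\vp}{\varphi}
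\newcommand{\om}{\omega}\newcommand{\lan}{\langle}\newcommand{\ran}{\rangle}
\newcommand{\ls}{\lesssim}\newcommand{\gs}{\gtrsim}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\spec}{spec}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The Abrikosov lattice as the BdG ground state]{The Abrikosov lattice as the ground state of the Bogoliubov-de Gennes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Bogoliubov-de Gennes equations of the BCS theory in the plane, in a prescribed constant magnetic field. For weak fields, and temperatures in an interval below the critical one, we prove that the triangular vortex lattice is the exact ground state. It minimizes the free energy per unit area among all periodic states, whatever their period cell, and it is the only minimizer up to symmetries. At weak coupling we prove the same along the whole upper critical field curve, $0<T<T_c$, among the states whose pair amplitude lies below a threshold independent of the cell. The proofs rest on a rigidity theorem in the lowest Landau level, on a representation of the nonlocal quartic term of the BCS theory as a positive mixture of Gaussians, and on the recently constructed sharp Gaussian minorants for the triangular lattice.
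\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
The Bogoliubov-de Gennes (BdG) equations are the Euler-Lagrange equations of the BCS theory of superconductivity (see \cite{BLS,HS}). Since the work of Abrikosov \cite{Abr} and of Kleiner, Roth and Autler \cite{KRA}, their ground state just below the upper critical field has been expected to be a triangular lattice of vortices. This expectation has three parts:
\begin{itemize}
\item Existence of vortex lattice solutions;
\item Optimality of the triangular lattice among lattices;
\item Optimality among all states, including those with defects, grains or long waves.
\end{itemize}
Chenn and Sigal \cite{CS} addressed the first by minimizing the free energy in a given cell, and proposed vortex lattices as candidates for the ground state. In this paper we address the second and the third.

In the Ginzburg-Landau theory near the upper critical field, the first two parts are well understood, see \cite{TS}. That theory has been derived from the BCS theory near the zero-field critical temperature $T_c$ \cite{FHSS,FHL,DHM}. The derivations give the leading order of the energy in a cell with a fixed number of flux quanta, and do not identify exact minimizers. Away from $T_c$ the Ginzburg-Landau theory does not apply. There the critical field and the energy of lattices were computed in the physics literature \cite{HW,Eil,KM}, with the triangular lattice again favoured.

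The third part has become accessible through the construction in \cite{OAI} of the sharp Gaussian minorants conjectured by Cohn and Kumar \cite{CK}. From it, Di Fratta and Slastikov \cite{DS1} and Cheng \cite{Ch} deduced that the triangular lattice minimizes the ratio $\lan|\psi|^4\ran/\lan|\psi|^2\ran^2$ in the lowest Landau level. Cheng also obtained stability on each fixed torus, and a uniform control of radial correlations. In \cite{DS2}, a single crystal is shown to emerge asymptotically in a rapidly rotating Bose gas. These are the works closest to ours. They do not treat the BCS theory. For crystallization of point particles, see \cite{Th,MS}.

\subsection{The BdG equations}
Let $a_b(x)=\frac b2(-x_2,x_1)$ and $h_b=(-i\nabla-a_b)^2-\mu$ on $L^2(\R^2)$. We assume $\mu>0$ and choose units in which $\mu=1$. About the pair potential we assume that
\begin{equation}\label{V}
v\ne0\ \text{ is radial, bounded and compactly supported},\qquad v\le0,\qquad \hat v\le0 .
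\end{equation}
The last condition serves only to guarantee $s$-wave pairing. A \emph{state} is an operator
\[
\eta=\begin{pmatrix}\gamma&\alpha\\ \bar\alpha&1-\bar\gamma\end{pmatrix},\qquad 0\le\eta\le1,
\]
on $L^2(\R^2)\oplus L^2(\R^2)$. With $(v^\sharp\alpha)(x,y)=v(x-y)\alpha(x,y)$ and $f_T(E)=(1+e^{E/T})^{-1}$, the BdG equations at temperature $T>0$ read
\begin{equation}\label{BdG}
\eta=f_T\begin{pmatrix}h_b&v^\sharp\alpha\\ v^\sharp\bar\alpha&-\bar h_b\end{pmatrix}.
\end{equation}
As in \cite{FHSS,FHL,DHM}, the magnetic field is prescribed and the direct and exchange terms are omitted.

\subsection{Magnetic translations and the free energy}
The magnetic translations are $u_sf(x)=e^{\frac{ib}2s\wedge x}f(x-s)$. They act on $\gamma$ by conjugation and on the kernel $\alpha$ by $U_s=u_s\otimes u_s$. Two states are \emph{equivalent} if they differ by a magnetic translation, a rotation and a constant phase in $\alpha$.

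A state is \emph{periodic} if there is a lattice $\cL$, with cell area in $\frac{2\pi}b\Z$, such that $u_s\gamma u_s^*=\gamma$ and $U_s\alpha=e^{ic_s}\alpha$ for all $s\in\cL$ and some $c_s\in\R$, and if $\underline{\Tr}((h_b+2)\gamma)<\infty$. Here $\underline{\Tr}$ is the trace per unit area. The lattice may depend on the state. The free energy per unit area is
\begin{equation}
F_T(\eta)=\underline{\Tr}(h_b\gamma)+\tfrac12\underline{\Tr}(\alpha^*v^\sharp\alpha)+T\,\underline{\Tr}(\eta\ln\eta).
\end{equation}

\subsection{Candidates for the ground state}
The \emph{normal state} $\eta_{\rm n}$ has $\gamma=f_T(h_b)$ and $\alpha=0$. Let $w=|v|^{1/2}$, acting on kernels as multiplication by $w(x-y)$. The stability of $\eta_{\rm n}$ is decided by the Birman-Schwinger operator
\begin{equation}\label{L}
L_{Tb}=1-w\,\frac{\tanh(h_x/2T)+\tanh(h_y/2T)}{2(h_x+h_y)}\,w
\end{equation}
on symmetric functions in $L^2(\R^2\times\R^2)$, where $h_x,h_y$ denote $h_b$ in the two variables. We set
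\[
T_c(b)=\sup\{T:\inf\spec L_{Tb}<0\},\qquad T_c=T_c(0).
\]

A \emph{triangular vortex lattice} is a state with $\alpha\neq0$ which is invariant, up to constant phases in $\alpha$, under the rotation by $\pi/3$ and under the magnetic translations by a triangular lattice of cell area $\pi/b$. Each cell then carries one flux quantum for Cooper pairs.

Write $X=(x+y)/2$ and $r=x-y$. The \emph{amplitude} of a state is
\[
|\eta|=\sup_{j\in\Z^2}\Big(\int_{X\in j+[0,1)^2}|v(x-y)|\,|\alpha(x,y)|^2\,dx\,dy\Big)^{1/2}.
\]

\subsection{Results}
We write $A\ls B$ for $A\le CB$. No constant depends on a period cell unless we say so.

\begin{theorem}[Weak fields]\label{thm1}
Assume \eqref{V}. For every sufficiently small $b>0$ there is $\e>0$ with the following properties.

(i) For $T_c(b)-\e<T<T_c(b)$, equations \eqref{BdG} have a solution $\eta_\triangle$ which is a triangular vortex lattice, and
\[
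F_T(\eta)\ge F_T(\eta_\triangle)\qquad\text{for every periodic state }\eta .
\]
Equality holds if and only if $\eta$ is equivalent to $\eta_\triangle$. Moreover, $|\eta_\triangle|\to0$ as $T\uparrow T_c(b)$.

(ii) For $T_c(b)\le T<T_c(b)+\e$, the normal state is the only minimizer among periodic states.
\end{theorem}

The second result leaves the Ginzburg-Landau regime. Let $\beta_*=\frac12\pi^2e^{-\gamma_E}$, with $\gamma_E$ Euler's constant. For $0<\beta<\beta_*$ the Helfand-Werthamer equation
\begin{equation}\label{HW}
H(t,\beta):=\ln t+\int_0^\infty\big(1-e^{-\beta s^2/2}\big)\frac{\pi t\,ds}{\sinh\pi ts}=0
\end{equation}
has a unique solution $t(\beta)$, and $t(\beta)$ takes every value in $(0,1)$ (see Section \ref{sec:lin}).

\begin{theorem}[All temperatures, at weak coupling]\label{thm2}
Assume \eqref{V} and fix $0<\beta<\beta_*$. Take the potential $\lambda v$ and the field $b=\beta T_c^2$, where $T_c$ depends on $\lambda$. Then $T_c(b)/T_c\to t(\beta)$ as $\lambda\to0$. For every sufficiently small $\lambda>0$ there are $\delta,\e>0$ such that statements (i) and (ii) of Theorem \ref{thm1} hold in the class of periodic states with $|\eta|\le\delta$.

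The restriction $|\eta|\le\delta$ can be dropped if, at $T=T_c(b)$, equations \eqref{BdG} have no solution with $0<|\eta|<\infty$.
\end{theorem}

The threshold $\delta$ depends neither on $T$ nor on the cell, whereas $|\eta_\triangle|\to0$. The competitors are not assumed to resemble a lattice, even locally.

\medskip\noindent{\bf Remarks.}

\begin{rem}[Method]
On a cell of diameter $R$ the lattice has modes of stiffness $R^{-4}$ \cite{Ch}. So perturbation theory around the minimizer of $\lan|\psi|^4\ran$ gives nothing uniform in the cell. We use instead the mean square \emph{local} distance $\cD$ to the triangular lattices. Theorem \ref{thm:rig} shows that every symmetric local energy changes by $O(\cD)$, while positive mixtures of Gaussian energies increase by at least $c\cD$. Proposition \ref{prop:Q} shows that at weak coupling the quartic term of the BCS theory is such a mixture at every temperature.
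\end{rem}

\begin{rem}[Scope]
Unlike \cite{CS}, we do not couple \eqref{BdG} to Amp\`ere's law. This corresponds to a thin film or an extreme type II material. The constants $\e$ and $\delta$ are not explicit. For weak fields we prove that no first order transition intervenes. In the setting of Theorem \ref{thm2} we expect the same but do not prove it, which is the reason for the bound on the amplitude.
\end{rem}

The paper is organized as follows. In Section \ref{sec:gap} we pass from states to pair fields. Section \ref{sec:rig} contains the rigidity theorem. Sections \ref{sec:lin} and \ref{sec:Q} treat the quadratic and quartic terms of the free energy. Theorems \ref{thm2} and \ref{thm1} are proven in Sections \ref{sec:red} and \ref{sec:glob}. Resolvent estimates are collected in the appendix.

\section{The gap equation}\label{sec:gap}

Let $v$ be supported in $|r|\le R_0$. A \emph{pair field} is a locally square integrable function $\vp(X,r)$, even in $r$ and supported in $|r|\le R_0$. Let $1_j$ be the indicator of $X\in j+[0,1)^2$, and put
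\[
|\vp|_j=\|1_j\vp\|_2,\qquad [\vp]_k=\sup_j\lan j\ran^{-k}|\vp|_j,\qquad \cX=\{\vp:[\vp]_0<\infty\}.
\]
Thus $|\eta|=[w\alpha]_0$. For $\vp\in\cX$ the operator $D$ with kernel $w\vp$ is bounded. Let
\[
H_\vp=\begin{pmatrix}h_b&-D\\-\bar D&-\bar h_b\end{pmatrix},\qquad\eta_\vp=f_T(H_\vp),\qquad\cN(\vp)=\vp-w\alpha_\vp,
\]
where $\alpha_\vp$ is the upper right entry of $\eta_\vp$. Then \eqref{BdG} says that $\eta=\eta_\vp$ with $\cN(\vp)=0$.

Sums over $\om$ run over $\pi T(2\Z+1)$, and $G=G_\om=(h_b-i\om)^{-1}$. From $f_T(E)=\frac12-T\sum_\om(E-i\om)^{-1}$ and the Schur complement formula,
\begin{equation}\label{alpha}
\alpha_\vp=T\sum_\om GD\,(1+\bar G\bar DGD)^{-1}\bar G .
\end{equation}

\begin{lemma}\label{lem:N}
Let $(T,b)$ range over a compact subset of $(0,\infty)\times[0,\infty)$.

(a) On bounded subsets of $\cX$, $\ |\cN(\vp)-\cN(\vp')|_j\ls\sum_{j'}e^{-c|j-j'|}|\vp-\vp'|_{j'}$.

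(b) For small $[\vp]_0$, $\ \cN(\vp)=\sum_{n\ \rm odd}N_n(\vp,\dots,\vp)$, where $N_1=L_{Tb}$ and $N_3(\vp)=wT\sum_\om GD\bar G\bar DGD\bar G$. The $N_n$ are real-multilinear and analytic in $T$, and for each $i$
\[
|N_n(\vp_1,\dots,\vp_n)|_j\le C^n\sum_{j'}e^{-c|j-j'|}|\vp_i|_{j'}\prod_{i'\ne i}[\vp_{i'}]_0 .
\]

(c) $[w\alpha_\vp]_0\le\e[\vp]_0+C_\e$ for every $\e>0$. On bounded subsets of $\cX$, the maps $w\alpha_\vp$, $(1-L_{Tb})\vp$ and $N_3(\vp)$ have precompact range in $L^2_{\rm loc}$ and are continuous in $(T,b,\vp)$ for the $L^2_{\rm loc}$ topology.
\end{lemma}

The proof is in Appendix \ref{app}. By (c), the solutions of $\cN(\vp)=0$ in $\cX$ are uniformly bounded and precompact in $L^2_{\rm loc}$.

We call a power series $\sum_nA_n$ \emph{local} if, for each $i$ and for $k\in\{0,60\}$,
\[
[A_n(\vp_1,\dots,\vp_n)]_k\le C^n[\vp_i]_k\prod_{i'\ne i}[\vp_{i'}]_0 .
\]
By (b), $\cN$ is local. For a local series, any set $I$ of at most four indices, and $0\le k\le10$,
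\begin{equation}\label{multi}
|A_n(\vp_1,\dots,\vp_n)|_0\le C^n\prod_{i\in I}[\vp_i]_k\prod_{i\notin I}[\vp_i]_0 .
\end{equation}
To see this, split each $\vp_i$, $i\in I$, into cells $j_i$ and use $\min_i\lan j_i\ran^{-60}\le\prod_i\lan j_i\ran^{-15}$.

A \emph{periodicity class} is the space of pair fields with $U_s\vp=e^{ic_s}\vp$, $s\in\cL$, for given $\cL$ and $(c_s)$. On such a space, inner products are taken per unit area in $X$. Define
\begin{equation}\label{G}
\cG(\vp)=\int_0^1\Re\lan\vp,\cN(s\vp)\ran\,ds .
\end{equation}

\begin{lemma}\label{lem:G}
On each periodicity class, $\cG$ has gradient $\cN$ and attains its minimum. For every periodic state,
\begin{equation}\label{FG}
F_T(\eta)-F_T(\eta_{\rm n})\ge\cG(w\alpha),\quad\text{with equality if and only if }\eta=\eta_{w\alpha}.
\end{equation}
\end{lemma}

\begin{proof}
In each Bloch fiber $h_b$ has compact resolvent and $D$ is Hilbert-Schmidt. By the Gibbs variational principle (see \cite{BLS,FHSS}), $\eta_\vp$ is the unique minimizer, among the states with the given periodicity, of
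\[
\underline\Tr(h_b\gamma)-\Re\lan\vp,w\alpha\ran+T\,\underline\Tr(\eta\ln\eta).
\]
Call the minimum $M(\vp)$. Then $M(\vp')-M(\vp)$ lies between $-\Re\lan\vp'-\vp,w\alpha_{\vp'}\ran$ and $-\Re\lan\vp'-\vp,w\alpha_{\vp}\ran$, so $M$ has gradient $-w\alpha_\vp$. Hence $\cG(\vp)=\frac12\|\vp\|^2+M(\vp)-M(0)$, and the choice $\vp=w\alpha$ gives \eqref{FG}.

On a fixed class, $\|\cdot\|$ and $[\,\cdot\,]_0$ are equivalent norms, so $\cG$ is coercive by Lemma \ref{lem:N}(c). Ekeland's principle gives a minimizing sequence with $\cN(\vp_n)\to0$. By the same lemma it has a convergent subsequence.
\end{proof}

\section{Rigidity in the lowest Landau level}\label{sec:rig}

\subsection{Statement}
Let $\cE$ be the space of functions $\psi(z)=f(z)e^{-\pi|z|^2/2}$ with $f$ entire, and put $[\psi]_k=\sup\lan z\ran^{-k}|\psi(z)|$. Let $\sG$ be the group generated by the phases, the rotations and the magnetic translations $T_a\psi(z)=e^{i\pi a\wedge z}\psi(z-a)$. It also acts on the plane, by rigid motions. By Cauchy's estimates for $T_{-a}\psi$, sets bounded in $[\,\cdot\,]_k$ are precompact for locally uniform convergence, and $[\xi\psi]_{k+2}\ls|\xi|[\psi]_k$ for $\xi$ in the Lie algebra $\fg$.

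Let $\Lambda=a_0(\Z+e^{i\pi/3}\Z)$ have cell area one, and let $\sigma,\zeta,\wp$ be its Weierstrass functions. Legendre's relation and the sixfold symmetry give $\zeta(z+s)=\zeta(z)+\pi\bar s$ for $s\in\Lambda$. Hence
\[
\theta(z)=c\,\sigma(z)e^{-\pi|z|^2/2}
\]
satisfies $T_s\theta=\pm\theta$. We fix $c>0$ by $\lan|\theta|^2\ran=1$, where $\lan\cdot\ran$ denotes the mean over the plane. The stabilizer $\Gamma\subset\sG$ of $\theta$ has one element over each orientation preserving symmetry of $\Lambda$. Differentiating the action gives
\begin{equation}\label{gtheta}
\fg\theta=\big\{\theta\cdot(ic-a\zeta+\pi\bar az+i\rho z\zeta):\ c,\rho\in\R,\ a\in\C\big\},
\end{equation}
so $\xi\mapsto\xi\theta$ is injective. The orbit $\cM=\sG\theta$ is a compact manifold, which is embedded by restriction to any disc $B_R=\{|z|<R\}$. Therefore
\begin{equation}\label{emb}
[\Theta-\Theta']_2\ls\|\Theta-\Theta'\|_{L^2(B_{1/2})}\qquad(\Theta,\Theta'\in\cM).
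\end{equation}

We call $\psi\in\cE$ \emph{normalized} if $T_s\psi$ is a multiple of $\psi$ for all $s$ in some lattice, and $\lan|\psi|^2\ran=1$. For such $\psi$ we set
\[
d(x)=\inf_{\Theta\in\cM}[T_{-x}\psi-\Theta]_6,\qquad\cD(\psi)=\lan d^2+d^4\ran .
\]
Thus $\cD(\psi)=0$ only on $\cM$.

A \emph{density} is a real $C^2$ function $W$ on a ball $\{\psi\in\cE:[\psi]_0<R\}$, $2[\theta]_0\le R\le\infty$, which is invariant under phases and rotations about $0$, has $W(0)=0$ and $W'(0)=0$, and satisfies
\[
|W''(\psi)(u,u')|\le\|W\|\,(1+[\psi]_{10})^2[u]_{10}[u']_{10}
\]
with a finite best constant $\|W\|$. We write $\lan W\ran_\psi$ for the mean of $x\mapsto W(T_{-x}\psi)$.

The main examples come from the expansion
\begin{equation}\label{cM}
\psi(Z+\tfrac u2)\psi(Z-\tfrac u2)=\sum_{M\ge0}c_M(Z)p_M(u),\qquad p_M(u)=\frac{(\pi/2)^{M/2}}{\sqrt{2\,M!}}\,u^Me^{-\pi|u|^2/4}.
\end{equation}
The $p_M$ are orthonormal, $c_M(Z)e^{\pi|Z|^2}$ is entire, and $c_M=0$ for odd $M$. Integrating \eqref{cM} against $\bar p_M$ shows that $|c_M(0)|^2$ is a density of norm $\ls(1+M)^{22}$. Its mean is $V_M(\psi)=\lan|c_M|^2\ran$. For a finite positive measure $m$ on $[0,\frac12]$ put
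\[
Q_m(\psi)=\int\sum_MV_M(\psi)\,y^M\,dm(y).
\]
For instance, $Q_{\delta_0}(\psi)=2\lan|\psi|^4\ran$.

\begin{theorem}\label{thm:rig}
Let $\psi$ be normalized.

(i) If $\psi$ is in the domain of a density $W$, then $|\lan W\ran_\psi-\lan W\ran_\theta|\le C\|W\|\cD(\psi)$, with $C$ absolute.

(ii) If $m$ has infinite support, or $m=\delta_0$, then $Q_m(\psi)-Q_m(\theta)\ge c_m\cD(\psi)$, with $c_m>0$.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:rig}(i)}
We must show that the first order terms cancel in the mean. For particles, a cancellation of this kind is central to \cite{Th}. We obtain it by averaging $\psi$ over frames attached to its own zeros, and applying the following lemma. Let $\Gamma_1\subset\Gamma$ consist of the elements over the rotations by $\pm\pi/3$ and over the six shortest translations.

\begin{lemma}\label{lem:coh}
Let $u\in\cE$, and suppose that for each $\gamma\in\Gamma_1$ there is $\xi_\gamma\in\fg$ with $[\gamma u-u-\xi_\gamma\theta]_8\le\e$. Then $[u-t\theta-\xi\theta]_9\ls\e$ for some $t\in\R$ and $\xi\in\fg$.
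\end{lemma}

\begin{proof}
The hypothesis is unchanged if we add to $u$ an element of $\mathcal T=\R\theta+\fg\theta$. Let $|u|_*=\sup_{B_3}|u|$. Restricting the hypothesis to $B_1$ gives $|\xi_\gamma|\ls\e+|u|_*$. Moving from $z$ to $B_3$ by $O(|z|)$ shortest translations then gives $[u]_9\ls\e+|u|_*$. So it suffices to bound the $|\cdot|_*$-distance of $u$ from $\mathcal T$ by $C\e$. If no such bound held, compactness would give $u\in\cE\setminus\mathcal T$ with $\gamma u-u\in\fg\theta$ for all $\gamma\in\Gamma_1$, and hence for all $\gamma\in\Gamma$.

The function $F=u/\theta$ is meromorphic, with at most simple poles, on $\Lambda$. Call the residues $\varrho(s)$. Averaging over the six rotations changes $u$ by an element of $\fg\theta$, so we may assume $F(e^{i\pi/3}z)=F(z)$. Then $\varrho(e^{i\pi/3}s)=e^{i\pi/3}\varrho(s)$ and $\varrho(0)=0$. By \eqref{gtheta},
\[
F(z+s)-F(z)=ic_s-a_s\zeta+\pi\bar a_sz+i\rho_sz\zeta\qquad(s\in\Lambda).
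\]
Taking residues gives $a_s=-\varrho(s)$ and $\varrho(s+s')-\varrho(s)-\varrho(s')=i\rho_ss'$. The left side is symmetric in $s,s'$ and $\rho_s$ is real, so $\rho_s=0$. Thus $\varrho$ is additive, and $\varrho(s)=As$ for some $A\in\C$.

The entire function $P=F-Az\zeta$ now satisfies $P(z+s)-P(z)=-2\pi(\Re A)\bar sz+{\rm const}$. So $P''$ is constant, and by the sixfold symmetry $P$ is constant. It follows that $\Re A=0$ and $u\in\mathcal T$, a contradiction.
\end{proof}

\textbf{Part 1: frames.} Let $(p,p')$ be an ordered pair of distinct zeros of $\psi$, with $p$ simple. Its \emph{frame} is the unique $g\in\sG$ such that $g0=p$, $g^{-1}p'>0$, and the entire factor of $g^{-1}\psi$ has positive derivative at $0$. Put $u_g=g^{-1}\psi-\theta$. Fix a small $\e_0$, and call the pair \emph{good} if $|p-p'|<\frac32a_0$ and $[u_g]_6<\e_0$. We label good pairs by their frames.

Suppose that $h\in\sG$ and that $\e=[h^{-1}\psi-\theta]_6$ is small. By Rouch\'e's theorem, in a fixed large disc the zeros of $h^{-1}\psi$ are simple, there is one near each point of $\Lambda$, and they depend analytically on $h^{-1}\psi$. Consequently,
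\begin{equation}\label{frame}
\text{the zeros near $h0$ and $ha_0$ have frame } g=he^\xi,\ \text{ with }\ |\xi|+[u_g]_6\ls\e .
\end{equation}
For a good $g$, the element of $\cM$ nearest to $g^{-1}\psi$ is $e^{\xi'}\theta$ with $\xi'$ small. Applying \eqref{frame} to $h=ge^{\xi'}$ gives $[u_g]_6\ls d(p)$. Also $d(p)\ls d(x)$ for $|x-p|\le1$. The first points $p$ of good pairs are uniformly separated, and each begins at most six good pairs. Let $\sum'$ denote the sum over good pairs modulo periods, divided by the area of the period cell. Then
\begin{equation}\label{sumu}
{\sum}'[u_g]_6^2\ls\cD .
\end{equation}
In particular, there are $O(\cD)$ good pairs per unit area with $[u_g]_6\ge c\e_0$.

\textbf{Part 2: the average in the frames.} Let $u_{\rm av}=\sum'u_g$. Fix $\gamma\in\Gamma_1$. If $[u_g]_6<c\e_0$, then \eqref{frame} with $h=g\gamma$ gives a good frame $g^\gamma=g\gamma e^\xi$, and
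\[
\gamma^{-1}u_g=e^\xi(\theta+u_{g^\gamma})-\theta=u_{g^\gamma}+\xi\theta+O([u_g]_6^2)\quad\text{in }[\,\cdot\,]_8 .
\]
The same construction with $\gamma^{-1}$ returns the original pair of zeros. So $g\mapsto g^\gamma$ is injective, and its range contains all good frames with $[u_g]_6<c'\e_0$. Summing and using \eqref{sumu}, we find that $\gamma^{-1}u_{\rm av}-u_{\rm av}$ lies within $O(\cD)$ of $\fg\theta$ in $[\,\cdot\,]_8$. By Lemma \ref{lem:coh},
\begin{equation}\label{ubar}
[u_{\rm av}-t\theta-\xi\theta]_9\ls\cD\quad\text{for some }t\in\R,\ \xi\in\fg .
\end{equation}

\textbf{Part 3: the energy.} For $[u]_6<\e_0$, let $\triangle(u)$ be the triangle formed by the zeros of $\theta+u$ near $0$, $a_0$ and $a_0e^{i\pi/3}$, and let
\[
\Phi(u)=\int_{\triangle(u)}\big[W(T_{-x}(\theta+u))-\lan W\ran_\theta\big]dx .
\]
Near a point with $d(x)<c\e_0$, the zeros of $\psi$ form a slightly deformed triangular lattice, and by \eqref{frame} the good pairs are exactly its oriented edges. So the triangles $g\triangle(u_g)$ cover almost every such point three times. They cover the other points a bounded number of times, and there $|W(T_{-x}\psi)|+|\lan W\ran_\theta|\ls\|W\|(d^2+d^4)$. Hence
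\[
\lan W\ran_\psi-\lan W\ran_\theta=\tfrac13{\sum}'\Phi(u_g)+O(\|W\|\cD).
\]
All elementary triangles of $\Lambda$ are equivalent under $\Gamma$, so $\Phi(0)=0$. The function $x\mapsto W(T_{-x}\theta)$ is Lipschitz with constant $\ls\|W\|$, so its integral over a triangle is $C^{1,1}$ in the vertices. Together with Taylor's formula for $W$, this gives
\[
\Phi(u)=\Phi'u+O(\|W\|[u]_6^2),\qquad|\Phi'u|\ls\|W\|[u]_{10},
\]
with $\Phi'$ real-linear. It extends by continuity to $\fg\theta$, and vanishes there because $\Phi(e^\xi\theta-\theta)=0$. By \eqref{sumu} and \eqref{ubar},
\[
\lan W\ran_\psi-\lan W\ran_\theta=\tfrac13t\,\Phi'\theta+O(\|W\|\cD).
\]
The number $t$ does not depend on $W$. For $W=|\psi(0)|^2$ the left side is zero and $\Phi'\theta=1$. Therefore $t=O(\cD)$, and (i) follows.\qed

\subsection{Two constraints which control $\cD$}
Comparing coefficients of $u^4$ in \eqref{cM} shows that $c_4e^{\pi|z|^2}$ is a constant multiple of
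\begin{equation}\label{hir}
ff''''-4f'f'''+3f''^2=f^2(6P^2-P''),\qquad P=-(\ln f)'' .
\end{equation}
The classical equation $\wp''=6\wp^2$ of the triangular lattice thus gives $V_4(\theta)=0$. In this section, Fourier transforms are taken with the kernel $e^{-2\pi iq\cdot x}$.

\begin{lemma}\label{lem:coer}
Let $\chi\ge0$ be a radial Schwartz function with $\chi(0)>0$, $\int\chi=1$ and $\operatorname{supp}\hat\chi\subset B_{1/2}$. Then, for normalized $\psi$,
\[
\cD(\psi)\ls V_4(\psi)+\big\lan(\chi*|\psi|^2-1)^2\big\ran .
\]
\end{lemma}

\begin{proof}
\textbf{Part 1: exact solutions.} Suppose that $\psi\in\cE$ satisfies $c_4=0$ and $\chi*|\psi|^2=1$. We claim that $\psi\in\cM$. The second equation shows that $\psi$ is bounded and does not tend to zero at infinity. By \eqref{hir}, $P''=6P^2$. So $P$ is $0$, or $(z-z_0)^{-2}$, or a translate of the $\wp$-function of a triangular lattice $\Lambda'$. Thus $f$ is $e^{A+Bz}$ times $1$, $z-z_0$ or $\sigma_{\Lambda'}(z-z_0)$. In the first two cases $\psi$ decays. In the third, $|\psi|$ is a periodic function times
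\[
\exp\big(\tfrac\pi2(|\Lambda'|^{-1}-1)|z|^2+\Re B'z\big),
\]
where $|\Lambda'|$ is the cell area. Hence $|\Lambda'|=1$ and $B'=0$, so $\psi$ is a multiple of an element of $\cM$. The multiple has modulus one since $\chi*|\theta|^2=1$.

\textbf{Part 2: linearized solutions.} Suppose that $u\in\cE$ grows polynomially and solves both equations linearized at $\theta$. We claim that $u\in\fg\theta$. The linearization of \eqref{hir} is a differential equation of order four. The symmetries of \eqref{hir} provide four independent solutions, $\sigma$, $z\sigma$, $\sigma'$ and $z\sigma'$. So, modulo $\fg\theta$, $u=\theta(A+Bz+Cz\zeta)$ with $A,C$ real. Then
\[
\Re\bar\theta u=|\theta|^2\big(A+\Re Bz+\pi C|z|^2\big)+\tfrac12C\,x\cdot\nabla|\theta|^2 .
\]
Convolution with $\chi$ removes all nonzero Fourier modes of $|\theta|^2$. Hence $\chi*(A+\Re Bz+\pi C|z|^2)=0$, and $A=B=C=0$.

\textbf{Part 3: localization.} Let $d_0(x)$ be the distance from $T_{-x}\psi$ to $\cM$ in $L^2(B_1)$. For $y\in\frac12\Z^2$, join $x$ to $x+y$ by $n_y=\lfloor2|y|\rfloor+1$ equal steps. Compare the best approximations at consecutive points using \eqref{emb}. This gives
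\[
d(x)\ls\sum_y\lan y\ran^{-6}\lan y\ran^2\sum_{j=0}^{n_y}d_0(x+jy/n_y).
\]
Since $\sum\lan y\ran^{-3}<\infty$, Minkowski's inequality yields $\cD\ls\lan d_0^2+d_0^4\ran$.

\textbf{Part 4: compactness.} Let $E=\lan\cdot\ran^{-3}*\big(|c_4|^2+(\chi*|\psi|^2-1)^2\big)$. If the lemma fails, there are $\psi_n$ with $\lan E\ran=o(\cD)$. By Part 3 there are $c>0$ and $K_n\to\infty$ such that $d_0^2+d_0^4-c(d^2+d^4)-K_nE$ has positive mean. After a translation it is positive at $0$. At that point
\[
d_0>0,\qquad d\ls d_0,\qquad E=o(d_0^2+d_0^4).
\]
Since $\int_{B_1}|\psi_n|^2\ls\int_{B_2}\chi*|\psi_n|^2$, we have $d_0^4\ls1+E$. So $d_0$ and $[\psi_n]_6$ are bounded. If $d_0$ has a positive limit point, a limit of the $\psi_n$ contradicts Part 1.

If $d_0\to0$, let $\Theta_n\in\cM$ be nearest to $\psi_n$ in $L^2(B_1)$. By \eqref{emb} and $d\ls d_0$, the functions $u_n=(\psi_n-\Theta_n)/d_0$ are bounded in $[\,\cdot\,]_6$. Along a subsequence, $\Theta_n\to\Theta$ and $u_n\to u$. The limit has norm one in $L^2(B_1)$, is real-orthogonal there to $\fg\Theta$, and solves both equations linearized at $\Theta$. This contradicts Part 2.
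\end{proof}

\subsection{Proof of Theorem \ref{thm:rig}(ii)}
We use the following result, whose proof is computer assisted. Let $k_\tau(q)=e^{-\pi\tau|q|^2}$.

\begin{theorem}[\cite{OAI}]\label{thm:OAI}
(a) For every $\tau\ge1$ there is a real radial Schwartz function $f_\tau$ with $f_\tau\le k_\tau$ and $\hat f_\tau\ge0$, such that $\mathcal U_\tau=k_\tau-f_\tau+\hat f_\tau$ vanishes on $\Lambda\setminus\{0\}$.

(b) Let $\mathcal Z$ be the union of the circles $\frac{\sqrt3}2|q|^2=n$, over the positive integers $n$ represented by $j^2+jk+k^2$ modulo $36$. The $f_\tau$ can be chosen so that every $\mathcal U_\tau$ vanishes on $\mathcal Z$, and $\mathcal U_1\ge c_R\dist(\cdot,\mathcal Z)^2$ on each $B_R$, with $c_R>0$.
\end{theorem}

Part (a) is \cite[Theorem 1.2]{OAI}. Part (b) comes from the interpolation equations and sign estimates in \cite[Sections 3--6]{OAI}; the lower bound is derived from those estimates in \cite[Proposition 4.3]{Ch}. We need (b) only for $m=\delta_0$, that is, only for Theorem \ref{thm1}.

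Let $\hat\rho(q)$ be the Fourier coefficients of $|\psi|^2$, and $S_\psi(q)=|\hat\rho(q)|^2e^{\pi|q|^2}$. The form factor identity (see \cite{Nier} or \cite[Proposition 4.4]{Ch}) states that $S_\psi(q)=|\lan\bar\psi\,T_{iq}\psi\ran|^2$ on the dual of the period lattice. Thus $0\le S_\psi\le S_\psi(0)=1$. Integrate the squared modulus of \eqref{cM} against $(\tau-1)^{-1}e^{-\pi|u|^2/(\tau-1)}$ and average over $Z$. This gives
\begin{equation}\label{gen}
(1+\tau)\sum_qS_\psi k_\tau=\sum_MV_M(\psi)y^M,\qquad y=\frac{\tau-1}{\tau+1}.
\end{equation}
With $\sL_M$ the Laguerre polynomials, $(1+\tau)k_\tau=2\sum_My^M\sL_M(2\pi|q|^2)k_1$. Hence $\sum_qS_\psi\,\sL_M(2\pi|q|^2)k_1=\frac12V_M$. The functions $\sL_M(2\pi|q|^2)k_1$ form a basis of the radial Schwartz space and have Fourier eigenvalues $(-1)^M$. Since $V_M=0$ for odd $M$, and by part (i), every radial Schwartz function $F$ satisfies
\begin{equation}\label{dual}
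\sum_qS_\psi F=\sum_qS_\psi\hat F,\qquad\Big|\sum_q(S_\psi-S_\theta)F\Big|\le\|F\|_{\cS}\,\cD(\psi),
\end{equation}
for a fixed continuous seminorm $\|\cdot\|_\cS$. Now $S_\theta$ is supported on a rotated copy of $\Lambda$. So \eqref{gen}, \eqref{dual} and Theorem \ref{thm:OAI}(a) give $\mathcal U_\tau(0)=\sum S_\theta k_\tau\ge1$ and
\begin{equation}\label{LP}
Y_\psi(y):=\sum_M\big(V_M(\psi)-V_M(\theta)\big)y^M=(1+\tau)\sum_{q\ne0}S_\psi\,\mathcal U_\tau\ge0\qquad(0\le y<1).
\end{equation}
For $y=0$ this is the argument of \cite{DS1,Ch}.

Suppose that (ii) fails, so that $\int Y_{\psi_n}dm=o(\cD(\psi_n))$ for some $\psi_n\notin\cM$. By (i), the Taylor coefficients of $Y_{\psi_n}/\cD(\psi_n)$ are $O((1+M)^{22})$. A subsequence therefore converges, locally uniformly in the unit disc, to an analytic function $Y$. It satisfies $Y\ge0$ on $[0,1)$ and $\int Y\,dm=0$. If $m$ has infinite support, then $Y\equiv0$.

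If $m=\delta_0$, then $Y(0)=0$. Fix $\tau$, and use a smooth radial cutoff at distance $R$ to split $\mathcal U_\tau$ into an inner and an outer part. By Theorem \ref{thm:OAI}(b) the inner part is at most $C_R\,\mathcal U_1$, so it contributes $o(\cD)$ to \eqref{LP}. The outer part vanishes on the support of $S_\theta$ and tends to zero in $\cS$ as $R\to\infty$. By \eqref{dual}, again $Y\equiv0$.

In both cases $V_4(\psi_n)=o(\cD)$ and $Y_{\psi_n}(0)=o(\cD)$. Choose $\chi$ as in Lemma \ref{lem:coer}, with $\mathcal U_1\ge\frac12$ on the support of $\hat\chi$. Then $\lan(\chi*|\psi_n|^2-1)^2\ran\le Y_{\psi_n}(0)$ by \eqref{LP}. This contradicts Lemma \ref{lem:coer}.\qed

\section{The normal state at the critical temperature}\label{sec:lin}

In this section and the next we treat two limits together:
\[
\text{(W)}\quad v\text{ fixed},\ b\to0;\qquad\qquad\text{(C)}\quad v\text{ replaced by }\lambda v,\ \lambda\to0,\ b=\beta T_c^2 .
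\]
Fourier transforms are now taken with the kernel $e^{-ip\cdot x}$.

\subsection{Structure of $L_{Tb}$}
Let $\ell=\sqrt{\pi/b}$ and $z=X/\ell$. In the variable $z$ the translation $U_{\ell a}$ becomes $T_a$, so $\sG$ acts on pair fields. The pair momentum $\Pi=-i\nabla_X-2a_b(X)$ commutes with the $T_a$. We have $L^2(dz)\simeq(\cE\cap L^2)\otimes\fh$, with the $T_a$ acting irreducibly on the first factor and $\Pi$ on the second. We realize $\fh$ as the closed span of
\[
\se_N(z)=(\pi^N/N!)^{1/2}\,\bar z^Ne^{-\pi|z|^2/2},\qquad N\ge0 .
\]
On $\fh$ the operator $\Pi/\sqrt b$ does not depend on $b$, and
\[
\Pi^2\se_N=2b(2N+1)\se_N,\qquad\lan\se_N,e^{iZ\cdot\Pi}\se_N\ran=\sL_N(b|Z|^2)e^{-b|Z|^2/2}.
\]
For $F\in L^1$, the operator $\int F(Z)e^{iZ\cdot\Pi}dZ$ is compact on $\fh$, and diagonal if $F$ is radial. Since $L=L_{Tb}$ commutes with magnetic translations, it suffices to study it on $\fF=\fh\otimes L^2_{\rm even}(|r|\le R_0)$.

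The kernel of $G_\om$ is $e^{\frac{ib}2y\wedge x}g^b_\om(x-y)$, with $g^b_\om$ radial. Writing $G_x,G_y$ for $G_\om$ in the two variables, we have $L=1-wT\sum_\om G_xG_y^*w$. That is,
\begin{gather}
L=1-\int k(Z)e^{-iZ\cdot\Pi}dZ,\qquad k=T\sum_\om k_\om,\label{Lk}\\
k_\om(Z;r,r')=w(r)w(r')\,e^{\frac{ib}4r'\wedge r}\,g^b_\om\big(Z+\tfrac{r-r'}2\big)\,\overline{g^b_\om\big(Z-\tfrac{r-r'}2\big)} .\notag
\end{gather}
Here $k(Z)=k(-Z)$ is a compact operator in the variable $r$. Define also, on $L^2(\R^2)$,
\[
B=B_{Tb}=wT\sum_\om G_\om^*G_\om w=w\,\frac{\tanh(h_b/2T)}{2h_b}\,w .
\]
It is decreasing in $T$. The next lemma is proven in Appendix \ref{app}. We put $g_\om=g^0_\om$ and $c_\om=\frac18\min(|\om|,1)$.

\begin{lemma}\label{lem:g}
Let $b\to0$ with $\sqrt b\ls T\ls1$. Then, uniformly in $\om$:

(a) $\int\|k_\om(Z)\|e^{c_\om|Z|}dZ\ls\|v\|_\infty|\om|^{-1}(1+|\om|)^{-1}$. The same bound holds for $k_\om-k_\om|_{b=0}$ with an extra factor $b+b^2T^{-7/2}$.

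(b) $\|g_\om^b-g_\om\|_\infty\ls b^2T^{-2}|\om|^{-1}$ and $\|B_{Tb}-B_{T0}\|\ls\|v\|_\infty(bT^{-1/2}+b^2T^{-3})$.

(c) For each $n\ge0$, the Fourier transform of $\lan x/\ell\ran^{2n}g^b_\om$ has $L^4$ norm $O(|\om|^{-3/4})$. Moreover, $\|\hat g^b_\om-\hat g_\om\|_4=o(|\om|^{-3/4})$.
\end{lemma}

In particular, $1-L$ is compact on $\fF$. Let $\tilde\vp=e^{ir\cdot\Pi/2}\vp$. This unitary map replaces the centre of mass by $y$, and undoes the magnetic translation by $y$ in the variable $x$. For $\vp$ even in $r$, expanding the squares gives
\begin{equation}\label{star}
\lan\vp,L\vp\ran=\lan\tilde\vp,(1-B)\tilde\vp\ran+\frac T2\sum_\om\|(G_x-G_y)w\vp\|^2 ,
\end{equation}
where $B$ acts in $r$. The lower bound by the first term goes back to \cite{FHL}.

At $b=0$, \eqref{star} shows that $T_c$ is the unique temperature with $\|B_{T0}\|=1$. Since $\hat v\le0$, the Perron-Frobenius theorem in momentum space shows that the top eigenvalue of $B_{T0}$ is simple. In case (W), let $\vp_0$ be its normalized eigenvector at $T_c$. It is radial and can be taken real.

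In case (C), let $\cV$ be the average over unit vectors $\bn$ of $\lambda^{-1}|we^{i\bn\cdot r}\ran\lan we^{i\bn\cdot r}|$. Its top eigenvalue $v_0$ is simple for the same reason, and we let $\vp_0$ be its real radial normalized eigenvector. Integrating over the circles $|p|={\rm const}$ gives the standard expansion (cf.\ \cite{HS})
\[
B_{T0}=\frac\lambda{4\pi}\big(\ln(1/T)\,\cV+\cV'+o(1)\big)\qquad(T\to0),
\]
with a fixed bounded operator $\cV'$. Hence $\lambda\ln(1/T_c)\to4\pi/v_0$ and $b=o(\lambda)$. By Lemma \ref{lem:g}(b), if $T/T_c\to t\in(0,\infty)$, then
\begin{equation}\label{Bt}
1-\|B\|=\frac{\lambda v_0}{4\pi}\big(\ln t+o(1)\big).
\end{equation}
In both cases (with $T\to T_c$ in (W)) the top eigenvalue of $B$ is separated from the rest of its spectrum by a fixed gap. Its eigenvector $\vp_*$ converges to $\vp_0$, and is radial because $B$ commutes with rotations.

\subsection{The kernel}

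\begin{proposition}\label{prop:lin}
In case (W), $T_c(b)\to T_c$. In case (C), $T_c(b)/T_c\to t(\beta)$. In both cases, at $T=T_c(b)$, the kernel of $L$ on $\fF$ is eventually spanned by a rotation invariant unit vector $\Psi$, and $\Psi\to\se_0\vp_0$ in the Schwartz space $\cS(\R^2_z;L^2_r)$.
\end{proposition}

\begin{proof}
We argue along subsequences. By continuity, $\inf\spec L=0$ at $T=T_c(b)$ whenever $T_c(b)>0$.

\textbf{Part 1: case (W).} Let $\bar k=\int k(Z)dZ$. On even functions $\bar k=B+O(b)$, by Lemma \ref{lem:g}. Since $k$ is even, \eqref{Lk} gives
\begin{equation}\label{LN}
L\,\se_N\vp_*=\se_N(1-\bar k)\vp_*+\tfrac12\int(Z\cdot\Pi)^2\se_N\;k(Z)\vp_*\,dZ+O_N(b^2).
\end{equation}
With \eqref{star}, this shows that $\inf\spec L=1-\|B\|+O(b)$ for $T$ near $T_c$. As $L\ge1-\|B\|$ and $B$ decreases in $T$, we get $T_c(b)\to T_c$. At $T=T_c(b)$ we have $1-\|B\|=O(b)$ and $(1-\bar k)\vp_*=O(b)$.

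Let $\vp\in\fF$ be a unit eigenvector at this temperature, with eigenvalue $E=O(b)$. By \eqref{star}, $\tilde\vp=\psi\vp_*+O(\sqrt b)$ with $\psi\in\fh$. Since $\vp$ is even in $r$,
\[
\int|\vp_*(r)|^2\lan\psi,(1-\cos r\cdot\Pi)\psi\ran\,dr\ls b .
\]
Use $1-\cos nx\le n^2(1-\cos x)$ with $n=\lfloor\e/\sqrt b\rfloor$. Then $\int|\vp_*|^2\cos(nr\cdot\Pi)dr$ has expectation at least $\|\psi\|^2-C\e^2$ in $\psi$, and it converges in norm to a compact contraction. So every weak limit $\psi_\infty$ of $\psi$ has norm one, and $\vp\to\psi_\infty\vp_0$ strongly.

Pair \eqref{LN} with $\vp$ and divide by $b$. We obtain
\[
\big(\lim E/b-A-(2N+1)A'\big)\lan\psi_\infty,\se_N\ran=0,
\]
where $A=\lim\lan\vp_0,(1-\bar k)\vp_*\ran/b$, and $A'=\frac12\int|Z|^2\lan\vp_0,k(Z)\vp_0\ran dZ$ at $(T_c,0)$. At $b=0$ and total momentum $P$, the expectation of $L$ in $\vp_0$ is $\frac12A'|P|^2+O(|P|^4)$, while the last term of \eqref{star} is $\gs|P|^2$ for small $P$. Hence $A'>0$.

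The trial vector $\se_0\vp_*$ gives $A+A'\ge0$, and the eigenvalue $E=0$ then forces $A=-A'$. So every eigenvector with $E\le A'b$ converges to a multiple of $\se_0\vp_0$. It follows that the kernel is one-dimensional and that the next eigenvalue is $\gs b$.

\textbf{Part 2: case (C).} Let $T/T_c\to t\in(0,\infty)$. Fix $\Omega\ge\pi$ and consider the finitely many terms $|\om|\le\Omega T$ in \eqref{star}. Their sum is
\[
T\sum_{|\om|\le\Omega T}\Big(\lan\tilde\vp,wG_\om^*G_\om w\tilde\vp\ran-\Big\lan\vp,\int k_\om(Z)e^{-iZ\cdot\Pi}dZ\,\vp\Big\ran\Big).
\]
Let $\nu=\lim|\om|/T_c$. For $\om>0$ we have $g_\om(x)=\frac i4H_0^{(1)}(\sqrt{1+i\om}\,|x|)$. The kernel of $G_\om^*G_\om$ is a phase times $\Im g^b_\om/\om$, so $\lambda^{-1}TwG_\om^*G_\om w\to\frac t{4\nu}\cV$ in norm. With $Y=T_cZ$, the asymptotics of the Hankel function, Lemma \ref{lem:g}(a) and dominated convergence give
\[
\lambda^{-1}Tk_{\pm|\om|}(Z)\,dZ\ \to\ \frac{t\,e^{-\nu|Y|}}{8\pi|Y|}\,\lambda^{-1}|we^{\pm i\hat Y\cdot r}\ran\lan we^{\pm i\hat Y\cdot r}|\,dY\quad\text{in }L^1,\qquad\hat Y=Y/|Y| .
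\]
So the sum of the second operators, divided by $\lambda$, converges in norm to a compact operator. Its compression to $\fh\otimes\vp_0$ is diagonal, with entries
\[
C_N=\frac{v_0t}4\sum_{|\om|\le\Omega T}\int_0^\infty e^{-\nu s}\,\sL_N(\beta s^2)e^{-\beta s^2/2}ds .
\]
The function $e^{-\nu s}/s$ is a positive mixture of Gaussians, and $\int_0^\infty\sL_N(x)e^{-px}dx=p^{-1}(1-p^{-1})^N$, where $|1-p^{-1}|<1$ for $p>\frac12$. Thus every frequency contributes positively to $C_0-C_N$. The lowest frequencies provide $\gamma_0>0$, independent of $\Omega$, with $C_0\ge\gamma_0$ and $C_0-C_N\ge\gamma_0$ for all $N\ge1$.

Let $\vp\in\fF$ be unit vectors with $\lan\vp,L\vp\ran=O(\lambda)$. By \eqref{star}, $\tilde\vp=\psi\vp_*+O(\sqrt\lambda)$, so $\vp$ converges weakly to some $\psi_\infty\vp_0$. Drop the terms $|\om|>\Omega T$, pass to the limit, and then let $\Omega\to\infty$. Using \eqref{Bt} and $\sum_\om e^{-\nu s}=1/\sinh\pi ts$, we find
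\begin{equation}\label{liminf}
\liminf\lambda^{-1}\lan\vp,L\vp\ran\ge\frac{v_0}{4\pi}H(t,\beta)+\gamma_0\big(1-|\lan\se_0,\psi_\infty\ran|^2\big).
\end{equation}

For $\vp=\se_0\vp_*$ there is equality in the limit. Indeed, the first term of \eqref{star} is then $1-\|B\|+O(b)$. For the dropped terms, let $\pi_x,\pi_y$ be the one-particle magnetic momenta, so that $G_x-G_y=-G_xG_y(\pi_x-\pi_y)\cdot\Pi$. We have $\|G_x\pi_x\|^2\ls(1+|\om|)\om^{-2}$. For $F$ supported in $|r|\le R_0$ we have $\|G_yF\|^2\ls\|g^b_\om\|_2^2\|F\|^2\ls|\om|^{-1}\|F\|^2$, by \eqref{gp} and \eqref{gb}. So these terms sum to at most
\[
C\lambda bT\sum_{|\om|>\Omega T}(1+|\om|)|\om|^{-3}\ls\lambda\big(\Omega^{-2}+o(1)\big).
\]

Thus $\lambda^{-1}\inf\spec L\to\frac{v_0}{4\pi}H(t,\beta)$, locally uniformly in $t$. By \eqref{liminf}, the lowest eigenvalue is simple, its eigenvector converges to $\se_0\vp_0$, and the gap above it is $\gs\lambda$. Now
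\[
H(t,\beta)=\int_0^\infty\Big(\frac\pi{\sinh\pi s}-e^{-\beta s^2/2}\frac{\pi t}{\sinh\pi ts}\Big)ds
\]
is strictly increasing in $t$ and in $\beta$, with $H(1,\beta)>0$, $H(t,0)=\ln t$ and $H(0+,\beta)=\frac12\ln(\beta/\beta_*)$. This proves the claims made about \eqref{HW}. Since $L\ge1-\|B\|>0$ for $T\ge2T_c$, we conclude that $T_c(b)/T_c\to t(\beta)$.

\textbf{Part 3: decay.} In both cases, at $T=T_c(b)$ the gap is $\gs\gamma_1:=\|v\|_\infty b/T^2$, and $\Psi\to\se_0\vp_0$ in norm. Being simple, $\Psi$ is an eigenvector of the rotations, so it is rotation invariant.

Let $F=\e\min(|\Pi_i|/\sqrt b,n)$, with $i=1$ or $2$. Conjugation by $e^{iZ\cdot\Pi}$ shifts $\Pi_i$ by at most $2b|Z|$. Hence, by \eqref{Lk} and Lemma \ref{lem:g}(a),
\[
\|e^FLe^{-F}+e^{-F}Le^F-2L\|\le2\int\|k(Z)\|\big(\cosh(2\e\sqrt b|Z|)-1\big)dZ\ls\e^2\gamma_1 .
\]
As $L\Psi=0$, this gives $\lan e^F\Psi,Le^F\Psi\ran\ls\e^2\gamma_1\|e^F\Psi\|^2$. For small fixed $\e$, the gap then implies
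\[
\|e^F\Psi\|\le2\lan\Psi,e^F\Psi\ran\le2e^{\e R}+2\big\|1_{|\Pi_i|>R\sqrt b}\,\Psi\big\|\,\|e^F\Psi\| .
\]
Since $\Psi$ converges, a large fixed $R$ bounds $\|e^F\Psi\|$, uniformly in $n$ and along the limit. All moments of the two canonical variables $\Pi_i/\sqrt b$ are therefore bounded. So the components of $\Psi$ along the $\se_N$ decay faster than any power of $N$, uniformly. This gives the convergence in $\cS$.
\end{proof}

\section{The quartic term}\label{sec:Q}

Let $T=T_c(b)$. For bounded $\psi$ and for $\vp\in\cX$ define
\[
J\psi=\int\psi(a)\,T_a\Psi\,da,\qquad J^*\vp(a)=\lan T_a\Psi,\vp\ran_{L^2(dz\,dr)} .
\]
The function $T_a\se_0(z)$ is the reproducing kernel of $\cE$. So $J$ commutes with $\sG$, $J^*$ takes values in $\cE$, $J^*J=1$ on $\cE$, and $JJ^*$ is the projection onto $\ker L$. For periodic $\psi\in\cE$ let
\[
Q(\psi)=\Re\lan J\psi,N_3(J\psi)\ran .
\]
This is the mean of the density $\Re\int q(a_1,a_2,a_3,0)\,\psi(a_1)\bar\psi(a_2)\psi(a_3)\bar\psi(0)\,da_1da_2da_3$, where
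\begin{equation}\label{q}
q(a_1,\dots,a_4)=\ell^{-2}\,T\sum_\om\Tr\big(GD_1\bar G\bar D_2GD_3\bar G\bar D_4\big),\qquad D_j=w\,T_{a_j}\Psi .
\end{equation}

\begin{proposition}\label{prop:Q}
In each limit, a positive multiple of $Q$ differs from $Q_m$ by the mean of a density whose norm tends to zero. In case (W), $m=\delta_0$. In case (C), $m$ is a nonzero, positive, absolutely continuous measure on $(0,\frac13)$.
\end{proposition}

\begin{proof}
\textbf{Part 1: bounds.} Write the arguments of $D_j$ as $\ell z_j\pm r_j/2$, with indices modulo $4$. Let $A(z;r)$ be the product of the four pair functions and the four magnetic phases in \eqref{q}, divided by $\lambda^2$ in case (C). Put $u=w\vp_0$, divided by $\sqrt\lambda$ in case (C), and $\psi_j=T_{a_j}\se_0$. By Proposition \ref{prop:lin}, $A\to A_0(z)\prod_ju(r_j)$ in $L^1(dr;\cS)$, where
\[
A_0(z)=e^{\frac{i\pi}2(z_1+z_3)\wedge(z_2+z_4)}\,\psi_1(z_1)\bar\psi_2(z_2)\psi_3(z_3)\bar\psi_4(z_4).
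\]
Let $g_j$ be alternately $\bar g^b_\om$ and $g^b_\om$. By Fourier inversion, $\ell^{-2}$ times the trace in \eqref{q} is, up to the factor $\lambda^2$ and a numerical constant,
\begin{equation}\label{four}
\int dr\,dK\,\hat A(K;r)\int dp\prod_{j=1}^4\hat g_j(p+K_j/\ell)\,e^{-i(p+K_j/\ell)\cdot(r_j+r_{j+1})/2}.
\end{equation}
Here $K_4=0$ and $\hat A(K;r)=\int A\,e^{i\sum K_j\cdot(z_j-z_{j+1})}dz$. By H\"older's inequality and Lemma \ref{lem:g}(c), \eqref{four} is $O(|\om|^{-3})\|\hat A\|_1$, and $g^b_\om$ may be replaced by $g_\om$ with error $o(|\om|^{-3})$.

To obtain decay in the $a_j$, multiply each $g_j$ by $\lan x/\ell\ran^{2n}$ and divide $A$ by the same factors. In the variables $z_j-a_j$, the new $A$ is a plane wave times a function whose seminorms in $L^1(dr;\cS)$ are $O(\prod_j\lan a_j-a_{j+1}\ran^{-2n})$. Hence \eqref{four} is $O(|\om|^{-3}\prod_j\lan a_j-a_{j+1}\ran^{-2n})$ for every $n$. The norm of the density is $\ls\int|q|\prod_j\lan a_j\ran^{10}da$. By dominated convergence it remains to find the limit of \eqref{four} for fixed $a_j$ and fixed $\om/T$. By the reproducing formula, the mean of the limiting density is then obtained by replacing each $\psi_j$ by $\psi$ and taking the value per unit area.

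\textbf{Part 2: case (W).} The limit of \eqref{four} is a positive constant times
\[
\int\hat u(p)^4|\hat g_\om(p)|^4dp\ \int A_0(z,z,z,z)\,dz .
\]
As $\hat u$ is real, this gives a positive multiple of $\lan|\psi|^4\ran$.

\textbf{Part 3: case (C).} Let $\nu=\lim|\om|\ell/2>0$, and put $p=(1+s/\ell)\bn$ with $|\bn|=1$. Then $2\ell^{-1}\hat g_{\pm|\om|}(p+K/\ell)\to(s+\bn\cdot K\mp i\nu)^{-1}$, and large $|s|$ contributes uniformly little to the $L^4$ norm. The integral over $r$ gives $\hat u(\bn)^4=v_0^2$. Insert
\[
(s\mp i\nu)^{-1}=\pm i\int_{\pm t>0}e^{-ist-\nu|t|}dt
\]
and integrate over $K$ and $s$. It follows that $\ell^{-3}$ times \eqref{four} converges to a positive constant, independent of $\om$, times
\begin{equation}\label{eil}
\int d\bn\int dz\int_{\min(t_1,t_3)>\max(t_2,t_4)}e^{-2\nu S}A_0(z+t_1\bn,\dots,z+t_4\bn)\,dt_1dt_2dt_3,
\end{equation}
where $t_4=0$ and $S=t_1+t_3-t_2-t_4$. This is the quartic term of the quasiclassical theory (cf.\ \cite{Eil}).

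We evaluate it per unit area on a periodic $\psi$. Put $x=t_1-t_3$ and $x'=t_2-t_4$, so that the domain is $S>|x|+|x'|$. Expand both $\psi(z_1)\psi(z_3)$ and $\psi(z_2)\psi(z_4)$ by \eqref{cM}. Their centres differ by $a=S\bn/2$. The mean over the centre $Z$ of the second pair is
\[
\big\lan e^{2\pi ia\wedge Z}c_M(Z+a)\bar c_{M'}(Z)\big\ran=e^{-\pi|a|^2}\lan c_M\bar c_{M'}\ran .
\]
Indeed, $e^{\pi|a|^2}$ times the function being averaged is holomorphic in $a$ and periodic in $Z$, and its derivatives $\partial_a$ and $\partial_Z$ coincide. The integral over $\bn$ removes the terms $M\neq M'$. So \eqref{eil} is a positive multiple of $\sum_MI_MV_M(\psi)$, where for even $M$
\[
I_M=\int_0^\infty\!\!\int_0^\infty\frac{(\pi xx'/2)^M}{M!}\,e^{-\pi(x^2+x'^2)/4}\int_{x+x'}^\infty e^{-2\nu S-\pi S^2/4}\,dS\,dx\,dx' .
\]

Substitute $x=\sqrt{2s/\pi}\,e^{\vartheta}$, $x'=\sqrt{2s/\pi}\,e^{-\vartheta}$ and $S=x+x'+S'$. Then
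\[
I_M=\frac2\pi\int_\R d\vartheta\int_0^\infty dS'\,e^{-2\nu S'-\pi S'^2/4}\int_0^\infty\frac{s^M}{M!}\,e^{-s(1+2\cosh2\vartheta)}\,e^{-c\sqrt s}\,ds,
\]
with $c=(2\nu+\pi S'/2)\sqrt{8/\pi}\cosh\vartheta>0$. We have
\[
e^{-c\sqrt s}=\int_0^\infty\frac{c\,e^{-c^2/4\tau}}{2\sqrt\pi\,\tau^{3/2}}\,e^{-s\tau}d\tau,\qquad\int_0^\infty\frac{s^M}{M!}e^{-s/y}ds=y^{M+1}.
\]
Take $1/y=1+2\cosh2\vartheta+\tau>3$. Then $I_M=\int y^Mdm_\nu(y)$, where $m_\nu$ is a positive absolutely continuous measure on $(0,\frac13)$ which does not depend on $M$. Its mass is $I_0=O(\nu^{-3})$. So $m=\sum_\om m_\nu$ is finite, and is the required measure.
\end{proof}

By Theorem \ref{thm:rig}, for small $b$ in case (W) and small $\lambda$ in case (C), there is $c>0$ such that
\begin{equation}\label{Qcoer}
Q(\theta)>0,\qquad Q(\psi)-Q(\theta)\ge c\,\cD(\psi)\quad\text{for all normalized }\psi .
\end{equation}

\section{Minimality of the vortex lattice: Proof of Theorem \ref{thm2}}\label{sec:red}

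We now fix $v$ and $b$ for which $\ker L$ is as in Proposition \ref{prop:lin} and \eqref{Qcoer} holds. Constants may depend on them. Write $T_*=T_c(b)$ and $L_*=L_{T_*b}$.

\begin{proposition}\label{prop:red}
There are $\delta,\e>0$ such that, for $|T-T_*|<\e$, the minimizers of $\cG$ among all periodic pair fields with $[\vp]_0\le\delta$ form the $\sG$-orbit of one field $\vp_T$. This field is $\Gamma$-invariant, solves $\cN(\vp_T)=0$, tends to zero in $\cX$ as $T\to T_*$, and is nonzero exactly when $T<T_*$.
\end{proposition}

\begin{proof}
\textbf{Part 1: reduction.} Let $P=JJ^*$, and let $R$ be the inverse of $L_*$ on $\ker P$, extended by zero. Both are contour integrals of the resolvent of $L_*$. By Lemma \ref{lem:N}(b) and the Combes-Thomas argument, their blocks between cells decay exponentially. The kernels of $J$ and $J^*$ decay rapidly. So all four maps are local.

For $\psi\in\cE$ and $P\phi=0$, the equation $(1-P)\cN(J\psi+\phi)=0$ reads
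\[
\phi=-R\,(\cN-L_*)(J\psi+\phi).
\]
For small $[\psi]_0$ and $|T-T_*|$, iteration gives a solution $\phi(\psi)$. It is $\sG$-equivariant and satisfies $[\phi]_0\ls(|T-T_*|+[\psi]_0^2)[\psi]_0$. It is a local power series, analytic in $T$. Indeed, each term of the iteration is a composition of local multilinear maps, and the constants are summed by the same scalar majorant series that gives convergence in $\cX$.

The inequality $L_*\gs1-P$ passes to periodic fields, with the same constant, by cutting off on large discs. By Lemma \ref{lem:N}(b) and Schur's test, $\cN'(\vp)-L_*$ has norm $\ls|T-T_*|+[\vp]_0^2$ on every periodicity class. So $\cG$ is strictly convex along $\ker P$ in a ball of $\cX$ which is independent of the class. Hence, for periodic $\vp$ with $[\vp]_0\le\delta$, and $\psi=J^*\vp$,
\begin{equation}\label{red}
\cG(\vp)\ge\cG_{\rm red}(\psi):=\cG(J\psi+\phi(\psi)),
\end{equation}
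with equality only if $\vp=J\psi+\phi(\psi)$.

\textbf{Part 2: expansion.} The gradient of $\cG_{\rm red}$ is the local series $n(\psi)=J^*\cN(J\psi+\phi(\psi))$. So $\cG_{\rm red}$ is the mean over translates of $\int_0^1\Re\bar\psi(0)\,n(s\psi)(0)\,ds$.

The linear part of $n$ is $e(T)\psi$, where the real number $e(T)$ is the Schur complement of $L_{Tb}$ on $\fF$ with respect to $\Psi$. It is analytic in $T$, and is negative exactly when $L_{Tb}$ has negative spectrum. By the definition of $T_*$ and by analyticity, $e<0$ on $(T_*-\e,T_*)$ and $e\ge0$ on $[T_*,T_*+\e)$. At $T=T_*$ the cubic part of $n$ is $J^*N_3(J\psi)$, because $J^*L_*=0$. Thus
\[
\cG_{\rm red}(\psi)=\tfrac12e(T)\lan|\psi|^2\ran+\tfrac14Q(\psi)+\mathcal R(\psi),
\]
where $\mathcal R$ consists of a quartic term of size $O(|T-T_*|)$ and of terms of degree at least six.

\textbf{Part 3: comparison.} If $\psi\ne0$, write $\psi=\kappa\hat\psi$ with $\hat\psi$ normalized and $0<\kappa\le[\psi]_0\ls\delta$. Apply \eqref{multi}, measuring four arguments in $[\,\cdot\,]_{10}$ and the others in $[\,\cdot\,]_0$. It shows that $\hat\psi\mapsto\kappa^{-4}\mathcal R(\kappa\hat\psi)$ is the mean of a density on the ball of radius $C\delta/\kappa$, of norm $\ls|T-T_*|+\delta^2$. The quadratic term has the same value at $\kappa\hat\psi$ and at $\kappa\theta$. For small $\delta$ and $\e$, Theorem \ref{thm:rig}(i) and \eqref{Qcoer} therefore give
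\begin{equation}\label{main}
\cG_{\rm red}(\kappa\hat\psi)\ge\cG_{\rm red}(\kappa\theta)+c\,\kappa^4\,\cD(\hat\psi).
\end{equation}

Since $Q(\theta)>0$, the function $\cG_{\rm red}(\kappa\theta)$ is uniformly convex in $\kappa^2$ for $\kappa\ls\delta$, with slope $\frac12e(T)$ at zero. It has a unique minimizer $\kappa_T\ls|e(T)|^{1/2}$, which is positive exactly when $T<T_*$. Put $\vp_T=J\kappa_T\theta+\phi(\kappa_T\theta)$, and decrease $\e$ so that its orbit lies in $[\vp]_0<\delta$. By \eqref{red} and \eqref{main}, this orbit is the set of minimizers. As $\vp_T$ is an interior minimizer in its class, $\cN(\vp_T)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The limit of $T_c(b)/T_c$ was found in Proposition \ref{prop:lin}. The state $\eta_{\vp_T}$ solves \eqref{BdG}. It is a triangular vortex lattice for $T<T_*$, and the normal state otherwise. For $|\eta|\le\delta$, Lemma \ref{lem:G} and Proposition \ref{prop:red} give
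\begin{equation}\label{chain}
F_T(\eta)-F_T(\eta_{\rm n})\ge\cG(w\alpha)\ge\cG(\vp_T)=F_T(\eta_{\vp_T})-F_T(\eta_{\rm n}).
\end{equation}
Equality holds exactly when $\eta=\eta_{w\alpha}$ and $w\alpha\in\sG\vp_T$.

Now suppose that $0$ is the only solution of $\cN(\vp)=0$ in $\cX$ at $T_*$. Then for $T$ near $T_*$ every solution has $[\vp]_0\le\delta$. Otherwise, translating and using Lemma \ref{lem:N}(c), we would obtain a nonzero solution at $T_*$. In particular the minimizers of $\cG$ in every periodicity class obey this bound. So \eqref{chain}, with its equality case, holds for all periodic states.
\end{proof}

\section{The ground state for small $b$: Proof of Theorem \ref{thm1}}\label{sec:glob}

It remains to exclude minimizers of large amplitude. The two propositions below do so in two steps. Call a periodicity class \emph{wide} if its lattice has no nonzero vector shorter than $1/b$. Every periodic field belongs to a wide class, as one sees by passing to a sublattice.

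\begin{proposition}\label{prop:s1}
Let $\delta_0>0$. If $(T,b)$ is close enough to $(T_c,0)$, then every minimizer of $\cG$ in a wide class satisfies $[\vp]_0\le\delta_0$.
\end{proposition}

\begin{proof}
\textbf{Part 1: a lower bound at $(T_c,0)$.} For a compactly supported pair field $\phi$, define $E(\phi)$ by \eqref{G}, with the ordinary $L^2$ product. We claim that
\begin{equation}\label{E4}
E(\phi)\ge c_M\sum_j|\phi|_j^4\qquad\text{if }[\phi]_0\le M .
\end{equation}
Let $D=w\phi$ and $A_\om=G_\om D$, and let $\|\cdot\|_{I^p}$ denote the Schatten norms. Integrating \eqref{alpha} gives
\[
2E(\phi)=\|\phi\|^2-T\sum_\om\ln|\det(1+A_\om\bar A_\om)| .
\]
By the inequalities of Weyl and Horn, $|\det(1+A\bar A)|\le\det(1+A^*A)$. Use $\ln(1+x)\le x$ for all $\om$, and $\ln(1+x)\le x-c_Mx^2$ for $\om=\pi T$. This gives
\[
2E(\phi)\ge\lan\tilde\phi,(1-B)\tilde\phi\ran+c_M\|A_{\pi T}\|_{I^4}^4 .
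\]

Write $\tilde\phi(y,r)=\psi(y)\vp_0(r)+\phi^\perp(y,r)$, with $\phi^\perp(y,\cdot)\perp\vp_0$. The first term is $\gs\|\phi^\perp\|^2$. Partition the plane into small equal squares $\square$. Then $\|A_{\pi T}\|_{I^4}^4\ge\sum_\square\|A_{\pi T}1_\square\|_{I^4}^4$. For the part $\psi\vp_0$ alone, $A_{\pi T}^*A_{\pi T}$ has kernel $\bar\psi(y)K(y-y')\psi(y')$, with $K$ continuous and $K(0)>0$. So, if the squares are small enough,
\[
\|A_{\pi T}1_\square\|_{I^4}\ge c\|1_\square\psi\|-C\|1_\square\phi^\perp\| .
\]
Since $\|1_\square\phi^\perp\|\ls M$, we obtain $\sum_\square\|1_\square\tilde\phi\|^4\le C_ME(\phi)$. This implies \eqref{E4}.

\textbf{Part 2: a Liouville argument.} Suppose that the proposition fails along $(T_n,b_n)\to(T_c,0)$. After translations, Lemma \ref{lem:N}(c) gives minimizers $\vp_n$ converging in $L^2_{\rm loc}$ to some $\vp\in\cX$, $\vp\ne0$. For a finite set $I\subset\Z^2$ put $\vp_I=\sum_{j\in I}1_j\vp$. Removing from $\vp_n$ the periodized copy of $(\vp_n)_I$ cannot lower $\cG$. In the limit this gives
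\[
\int_0^1\Re\lan\vp_I,\cN(\vp-\vp_I+s\vp_I)\ran\,ds\le0 .
\]
By Lemma \ref{lem:N}(a) and \eqref{E4},
\[
\sum_{j\in I}|\vp|_j^4\ls E(\vp_I)\ls\sum_{j\in I,\ j'\notin I}e^{-c|j-j'|}\,|\vp|_j|\vp|_{j'} .
\]

Let $\chi_j\ge0$ be finitely supported, and integrate this over the level sets $I=\{\chi^2>s\}$. We obtain
\[
\sum_j\chi_j^2|\vp|_j^4\ls\sum_{j,j'}e^{-c|j-j'|}|\chi_j^2-\chi_{j'}^2|\,|\vp|_j^2 .
\]
Now $|\chi_j^2-\chi_{j'}^2|\le2\chi_j|\chi_j-\chi_{j'}|+|\chi_j-\chi_{j'}|^2$. The Cauchy-Schwarz inequality and the boundedness of $\vp$ give
\[
\sum_j\chi_j^2|\vp|_j^4\ls\sum_{j,j'}e^{-c|j-j'|}|\chi_j-\chi_{j'}|^2 .
\]
In two dimensions, a logarithmic cutoff makes the right side arbitrarily small while $\chi=1$ on any given finite set. So $\vp=0$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:s2}
There is $\delta_0>0$ such that, for all small $b$ and $T=T_c(b)$, the only solution of $\cN(\vp)=0$ with $[\vp]_0\le\delta_0$ is $\vp=0$.
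\end{proposition}

\begin{proof}
Let $N=\cN-L$ and $M_j=\sup_{j'}\lan j-j'\ran^{-3/4}|\vp|_{j'}$. The exponent $3/4$ is less than one, while $\lan j\ran^{-3}$ is summable. Let $c_1>0$ be the value of $\lan\vp_0,N_3(\vp_0)\ran$ per unit area at $(T_c,0)$. It is a positive multiple of $\sum_\om\int\hat u^4|\hat g_\om|^4$, where $u=w\vp_0$.

\textbf{Part 1: local positivity.} Let $\e_1>0$. We claim that if $b$ and $\delta_0$ are small, then every solution with $[\vp]_0\le\delta_0$ satisfies
\begin{equation}\label{pos}
\Re\lan1_j\vp,N(\vp)\ran\ge c_1|\vp|_j^4-\e_1M_j^4\qquad\text{for all }j .
\end{equation}
Otherwise there are solutions $\vp_n$, with $b_n\to0$ and $[\vp_n]_0\to0$, which violate \eqref{pos} at $j=0$. Put $\phi_n=\vp_n/M_0$, so that $[\phi_n]_{3/4}=1$. By Lemma \ref{lem:N}(b), $L\phi_n=-N(\vp_n)/M_0\to0$ locally. By parts (b) and (c) of that lemma, a subsequence converges in $L^2_{\rm loc}$ to a solution of $L_{T_c0}\phi=0$ with $[\phi]_{3/4}\le1$.

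In the variable $X$, the operator $L_{T_c0}$ is a Fourier multiplier with a smooth operator-valued symbol. The symbol differs from $1$ by a compact operator, and by \eqref{star} it is strictly positive at nonzero momentum. Hence $\phi$ is a polynomial in $X$. By its growth it is constant in $X$, and so it is a multiple of $\vp_0$. Using \eqref{multi} to control the tails and the terms of order five and higher, we find
\[
M_0^{-4}\Re\lan1_0\vp_n,N(\vp_n)\ran\to c_1|\phi|_0^4=\lim c_1M_0^{-4}|\vp_n|_0^4 .
\]
This is a contradiction, and \eqref{pos} follows.

\textbf{Part 2: summation.} Let $\chi_j=\lan\e j\ran^{-5/4}$, $0<\e<1$, and $\chi=\sum_j\chi_j1_j$. Since $L\ge0$ and the blocks of $L$ decay exponentially,
\[
\Re\lan\chi^2\vp,L\vp\ran=\lan\chi\vp,L\chi\vp\ran+\tfrac12\sum_{j,j'}(\chi_j-\chi_{j'})^2\Re\lan1_j\vp,L1_{j'}\vp\ran\ge-C\e^2\sum_j\chi_j^2|\vp|_j^2 .
\]
Uniformly in $\e$ we have $\sum_j\chi_j^2\lan j-j'\ran^{-3}\ls\chi_{j'}^2$, and hence $\sum\chi_j^2M_j^4\ls\sum\chi_j^2|\vp|_j^4$. Test the equation with $\chi^2\vp$ and use \eqref{pos} with $\e_1$ small. As $\sum\chi_j^2\ls\e^{-2}$, we obtain
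\[
\sum_j\chi_j^2|\vp|_j^4\ls\e^2\sum_j\chi_j^2|\vp|_j^2\ls\e\Big(\sum_j\chi_j^2|\vp|_j^4\Big)^{1/2}.
\]
Letting $\e\to0$ gives $\vp=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $\delta_0$ from Proposition \ref{prop:s2}. Fix $b$ so small that Propositions \ref{prop:red} and \ref{prop:s2} apply, and that Proposition \ref{prop:s1} applies for all $T$ near $T_c(b)$. This is possible because $T_c(b)\to T_c$. Let $\delta$ be as in Proposition \ref{prop:red}.

For $T$ close to $T_c(b)$, every minimizer of $\cG$ in a wide class has $[\vp]_0\le\delta$. Otherwise there would be minimizers at temperatures $T_n\to T_c(b)$ with $\delta<[\vp_n]_0\le\delta_0$. After translations they would converge locally to a nonzero solution at $T_c(b)$ of norm at most $\delta_0$, contrary to Proposition \ref{prop:s2}.

Now let $\eta$ be any periodic state, and choose a wide class containing $w\alpha$. By Proposition \ref{prop:red}, the minimum of $\cG$ on this class is at least $\cG(\vp_T)$. So \eqref{chain} holds. If it is an equality, then $w\alpha$ is itself a minimizer in its class. Hence $[w\alpha]_0\le\delta$, $w\alpha\in\sG\vp_T$ and $\eta=\eta_{w\alpha}$. This proves (i), with $\eta_\triangle=\eta_{\vp_T}$, and (ii).
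\end{proof}

\appendix
\section{Resolvent estimates}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:N}]
The operator $D$ has finite range and norm $\ls[\vp]_0$. Its blocks between unit squares have Hilbert-Schmidt norms bounded by the nearby $|\vp|_j$. By the Combes-Thomas argument, conjugating $G_\om$ by $e^{c|x-j|}$, with $c$ small, leaves its norm $\ls|\om|^{-1}$. The same holds for $(H_\vp-i\om)^{-1}$ on bounded subsets of $\cX$. Part (a) follows from the resolvent identity and $\sum\om^{-2}<\infty$.

For (b), expand \eqref{alpha}. Conjugate the factors to the left of the $i$-th one by the weight, estimate the $i$-th factor in the Hilbert-Schmidt norm, and the others in the operator norm. The bounds persist for $T$ in a complex neighbourhood, which gives analyticity.

For (c), let $O$ be a disc. By \eqref{alpha}, $\alpha_\vp=T\sum G_\om DR_\om$, where $-R_\om$ is an entry of $(H_\vp-i\om)^{-1}$. So $\|R_\om\|\le|\om|^{-1}$ for every $\vp$. Also $\|e^{-c|x|}D\|_{I^2}\ls[\vp]_0$. The operator $1_OG_\om e^{c|x|}$ has norm $\ls|\om|^{-1}$ and maps boundedly into $H^1(O)$. By Rellich's theorem, for each $\e$ there is a finite rank projection $P$ on $L^2(O)$ with
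\[
\|(1-P)1_O\alpha_\vp\|_{I^2}\le\e[\vp]_0 .
\]
On the other hand $\|P\alpha_\vp\|_{I^2}^2\le\operatorname{rank}P$. With magnetic translations, this gives the first claim. Since $\alpha_\vp$ is symmetric, the same approximation holds from the right, which gives precompactness. Continuity follows from precompactness and the strong resolvent convergence of $H_\vp$. The terms of order one and three are treated in the same way.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:g}]
Let $\kappa=\sqrt{1+i|\om|}$. Then $|\kappa|\asymp(1+|\om|)^{1/2}$, $\Im\kappa\asymp|\om|/|\kappa|$ and $\Im\kappa\ge2c_\om$. The Hankel function satisfies $|g_\om(x)|\ls|\kappa x|^{-1/2}e^{-\Im\kappa|x|}$. With $\|f\|_{p,\om}=\|e^{c_\om|x|}f\|_p$, this gives
\begin{equation}\label{gp}
\|g_\om\|_{2,\om}^2\ls|\om|^{-1},\qquad\|g_\om\|_{4/3,\om}\ls T^{-1/4}|\om|^{-3/4},\qquad\|g_\om\|_{1,\om}\ls|\om|^{-1}\ \ (|\om|\ge1).
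\end{equation}
Since $g_\om$ is radial, $(h_b-i\om)g_\om=\delta+E_\om$, where $E_\om=\frac14b^2|x|^2g_\om$. We have $\|E_\om\|_{1,\om}\ls b^2T^{-7/2}\to0$ and $\|E_\om\|_2\ls b^2T^{-2}|\om|^{-1/2}$. So the equation $g^b_\om=g_\om-G_\om E_\om$ is solved by a Neumann series of twisted convolutions. Young's inequality gives, for $1\le p\le2$,
\begin{equation}\label{gb}
\|g^b_\om-g_\om\|_{p,\om}\ls b^2T^{-7/2}\|g_\om\|_{p,\om},\qquad\|g^b_\om-g_\om\|_\infty\le\|g^b_\om\|_2\|E_\om\|_2\ls b^2T^{-2}|\om|^{-1}.
\end{equation}

For (a), estimate $\|k_\om(Z)\|$ by the Hilbert-Schmidt norm and use the Cauchy-Schwarz inequality on unit squares in $Z$. This bounds the integral by $C\|v\|_\infty\|g^b_\om\|_{2,\om}^2$. Schur's test bounds it by $C\|v\|_\infty\|g^b_\om\|_{1,\om}^2$. Use the first bound for $|\om|\le1$ and the second otherwise. Both involve only the modulus of the kernel, so they also apply to the difference, in which the phase contributes $O(b)$.

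For (b), the kernel of $B$ is $w(r)w(r')e^{\frac{ib}2r'\wedge r}\,T\sum_\om\om^{-1}\Im g^b_\om(r-r')$. By \eqref{gb}, the sum changes by $O(b^2T^{-3})$ in $L^\infty$ when $b$ is set to zero. At $b=0$ its $L^2$ norm is $\ls T^{-1/2}$, by Plancherel's theorem. The phase is $1+O(b)$.

For (c), $\hat g_\om=(p^2-1-i\om)^{-1}$ has $L^4$ norm $\ls|\om|^{-3/4}$, and each derivative costs at most a factor $C/c_\om\ls\ell$. For $g^b_\om-g_\om$, the Hausdorff-Young inequality, \eqref{gp} and \eqref{gb} give the bound $Cb^2T^{-15/4}|\om|^{-3/4}$, also with the weight $\lan x/\ell\ran^{2n}$. Finally, $b^2T^{-15/4}\ls b^{1/8}\to0$.
\end{proof}

\end{document}
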